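# Local Shimura varieties are Stein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Hansen and Scholze that every local Shimura variety is Stein, at every finite level. The main step is a descent theorem: a reduced, quasi-compact, quasi-separated rigid space with an affinoid perfectoid pro-finite-étale cover is affinoid. We also prove that the compactly supported intersection cohomology of moduli spaces of local shtukas vanishes below the middle degree, without assuming that the cocharacter is minuscule. It follows that, for every reductive group, representations with supercuspidal $L$-parameter contribute only to the middle degree. The proofs are purely local.

## 1. Introduction

### 1.1. Previous results

Ito and Mieda [IM] proved that supercuspidal representations of $\mathrm{GSp}_4(\mathbb Q_p)$ occur in the compactly supported cohomology of the three-dimensional Rapoport–Zink tower only in degrees $2,3,4$. They expected all three degrees to occur. The general problem is to determine the degrees in which a local Shimura variety has cohomology, and in which supercuspidal representations occur.

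The central geometric prediction is the conjecture of Hansen and Scholze [Han, Conjecture 1.10] that local Shimura varieties are Stein. A rigid space is *Stein* if it is an increasing union of affinoid opens $U_n$ such that $U_n$ is relatively compact in $U_{n+1}$ and $\mathcal O(U_{n+1})\to\mathcal O(U_n)$ has dense image. To our knowledge, the best previous results are these.

* The conjecture was known for the Lubin–Tate and Drinfeld towers, for $\mu$-ordinary data, and for some Hodge–Newton reducible cases built from them [Han, §1.3].
* Yang [Yan] proved it for the basic datum with $G=\mathrm{GL}_n$, $n$ odd, and $\mu=(1,1,0,\dots,0)$. Mieda [Mie2] has announced a proof for fully Hodge–Newton decomposable data.
* Hansen [Han, Theorem 1.1] proved middle-degree concentration at supercuspidal $L$-parameters for local Shimura varieties that uniformize the basic locus of a global Shimura variety. He observed that the Stein conjecture would remove this global hypothesis.
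* Mieda [Mie1] and Hamann [Ham] proved duality theorems for the supercuspidal part of the cohomology. Hamann observed that, together with the Stein conjecture, these bound the degrees from above.

Koshikawa and Shin [KS, Remark 6.3.2] noted that the Stein conjecture also implies the lower bound in their conjectural range of degrees, for basic $b$ and minuscule $\mu$.

### 1.2. New results

Let $G$ be a connected reductive group over $\mathbb Q_p$. Groups over finite extensions are included by restriction of scalars. Let $b\in G(\breve{\mathbb Q}_p)$, let $\mu$ be a dominant cocharacter, and let $K\subset G(\mathbb Q_p)$ be compact open. Put $C=\mathbb C_p$, and let $\mathrm{Sht}_K$ be the moduli space of local shtukas over $C$ attached to $(G,b,\mu,K)$.

If $(G,b,\mu)$ is a local Shimura datum with reflex field $E$, then $\mathrm{Sht}_K$ comes from the local Shimura variety $M_K$, a smooth rigid space over $\breve E$.

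**Theorem A.** *For every local Shimura datum and every $K$, the space $M_K$ is Stein over $\breve E$.*

There is no restriction on $p$, on $b$, or on the type or ramification of $G$.

If $\mu$ is not minuscule, $\mathrm{Sht}_K$ is only a diamond, and it can be singular. The cohomological consequence of the Stein property still holds. Fix a prime $\ell\ne p$, and let $\Lambda$ be $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$.

**Theorem B.** *Let $(G,b,\mu,K)$ be arbitrary. Let $\mathcal S$ be a perverse $\Lambda$-sheaf in the Satake category, supported on $\mathrm{Gr}_{\le\mu}$. Then*
$$H^i_c(\mathrm{Sht}_K,\mathcal S)=0\qquad\text{for } i<0.$$
*In particular $H^i_c(M_{K,C},\Lambda)=0$ for $i<\dim M_K$.*

Call an $L$-parameter *supercuspidal* if it does not factor through a proper parabolic subgroup of the $L$-group. Let $i_1$ be the inclusion of the stratum of trivial bundles in $\mathrm{Bun}_G$. Let $T_W$ be the Hecke operator attached to $W\in\mathrm{Rep}_\Lambda(\widehat G)$ in [FS].

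**Theorem C.** *Let $\pi$ be an irreducible smooth $\Lambda$-representation of $G(\mathbb Q_p)$ whose Fargues–Scholze parameter is supercuspidal. For every $W$, the complex $T_Wi_{1!}\pi$ vanishes on the non-basic strata and is concentrated in degree $0$.*

*If $\Lambda=\overline{\mathbb Q}_\ell$ and $b$ is basic, then $\pi$ is a subquotient of $\varinjlim_K H^i_c(\mathrm{Sht}_K,\mathcal S)$ only if $i=0$.*

This is the middle-degree vanishing predicted alongside the Kottwitz conjecture, for all $G$ and all $\mu$. We also obtain the following general form of the Ito–Mieda theorem.

**Corollary D.** *Let $(G,b,\mu)$ be a basic, fully Hodge–Newton decomposable local Shimura datum with $G$ quasi-split. Let $d=\dim M_K$, and let $r$ be the semisimple $\mathbb Q_p$-rank of the $\sigma$-centralizer $G_b$. Then supercuspidal representations of $G(\mathbb Q_p)$ occur in $\varinjlim_KH^i_c(M_{K,C},\overline{\mathbb Q}_\ell)$ only for $d\le i\le d+r$.*

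For $\mathrm{GSp}_4$ this leaves degrees $3$ and $4$. By Theorem B the whole of $H^2_c$ vanishes, contrary to the expectation in [IM].

All of these results rest on one statement in rigid geometry.

**Theorem E.** *Let $F$ be a complete discretely valued field of residue characteristic $p$. Let $U$ be a reduced, quasi-compact, quasi-separated rigid space over $F$. Suppose that $U$ has a pro-finite-étale cover by an affinoid perfectoid space $X=\mathrm{Spa}(A,A^+)$.*

*(a) The space $U$ is affinoid.*

*(b) Let $U'\subset U$ be an open subset whose preimage is $\{|g_1|\le1,\dots,|g_m|\le 1\}$ for some $g_j\in A$. Then $U'$ is a Weierstrass domain in $U$.*

### 1.3. Method

Functions on $X$ need not descend to finite level, but they descend approximately. This suffices to construct a formal model with a line bundle that is ample on the special fibre and trivial on the generic fibre. Serre vanishing then produces actual functions. The argument is an analogue of Grauert's solution of the Levi problem.

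Scholze and Weinstein [SW13] embedded infinite-level Rapoport–Zink spaces in perfectoid polydiscs. In §3 we do the same for a suitable cover of an arbitrary shtuka space. Theorem B is proved by Morse theory, in the spirit of Andreotti–Frankel and of Kashiwara's non-characteristic deformation lemma.

### 1.4. Conventions and standard facts

Rigid spaces are adic spaces. A rigid space and its diamond have the same topological space and étale site [Sch, Lemma 15.6]. Limits are taken in diamonds. A *pro-finite-étale cover* is a cofiltered limit of finite étale surjections.

For a finite family of functions $f=(f_j)$ we write $\|f\|=\max_j|f_j|$. This is a pointwise maximum, and inequalities are understood at every point.

We use the following facts.

**(F1)** Over a cofiltered limit of spatial diamonds, quasi-compact opens, finite étale maps and quasi-compact separated étale maps descend to a finite stage. Étale cohomology commutes with such limits [Sch, Propositions 11.23 and 14.9].

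**(F2)** A pro-finite-étale cover of an affinoid perfectoid space is affinoid perfectoid. If $V$ is a connected affinoid rigid space, its universal pro-finite-étale cover $\widehat V=\varprojlim V'$ is affinoid perfectoid, and $\varinjlim\mathcal O(V')$ has dense image in $\mathcal O(\widehat V)$ [Sch, Lemma 15.3].

**(F3)** The vanishing locus of an ideal in an affinoid perfectoid space is affinoid perfectoid, and functions on it extend to the ambient space. Such *Zariski closed* immersions are stable under composition and under tilting [Sch, Theorem 5.8], [BS, Remark 7.5].

**(F4)** Every open cover of $\mathrm{Spa}(A,A^+)$ is refined by a cover of the form $\{|f_i|=\|f\|\}_i$, where $f_1,\dots,f_N$ generate the unit ideal [Hub1, Lemma 2.6].

## 2. Descent of affinoids

Let $\varpi$ be a uniformizer of $F$, and let $\kappa$ be the residue field.

**Lemma 2.1.** *Let $X\to U$ be a torsor under a profinite group $\Gamma$, with $X$ perfectoid. Let $f\in\mathcal O(X)$ and $\varepsilon\in|F^\times|$ satisfy $|\gamma f-f|\le\varepsilon$ for all $\gamma\in\Gamma$. Let $V\subset U$ be an affinoid open. For every sufficiently divisible $m$ there is $h\in\mathcal O(V)$ such that*
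$$|h-f^m|\le\varepsilon\max(|f|,\varepsilon)^{m-1}$$
*on the preimage of $V$.*

*Proof.* We may assume that $V$ is connected. Lift $\widehat V\to U$ to $X$ and pull back $f$. By (F2) there are a finite Galois cover $V'\to V$ and $f'\in\mathcal O(V')$ with $|f'-f|\le\varepsilon$ on $\widehat V$.

An element $\sigma\in\pi_1(V)$ changes the lift by an element of $\Gamma$. Hence $|\sigma f'-\gamma f|\le\varepsilon$ on $\widehat V$ for all $\sigma$ and $\gamma$. Take for $h$ a power of the norm $\prod_{\sigma\in\mathrm{Gal}(V'/V)}\sigma f'$, and let $m$ be the total number of factors. The inequality then holds on $\widehat V$ with any $\gamma f$ in place of $f$. The $\Gamma$-translates of the image of $\widehat V$ cover the preimage of $V$. ∎

*Proof of Theorem E(a).* We may assume that $U$ is connected. Its universal cover $\widehat U$ is a connected component of the affinoid perfectoid space $X\times_U\widehat U$, so it is affinoid perfectoid. Thus we may assume that $X\to U$ is a torsor under a profinite group $\Gamma$, which acts continuously on $A$.

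The quotient of an affinoid by a finite group is affinoid [BGR, §6.3.3]. So we may *shrink* $\Gamma$ at any time: that is, replace it by an open normal subgroup $\Gamma'$ and replace $U$ by $X/\Gamma'$.

**Step 1. A rational cover of $X$ that descends to an affinoid cover of $U$.** By (F4), choose $f_1,\dots,f_N\in A$ generating the unit ideal such that each
$$X_i=\{|f_i|=\|f\|\}$$
maps into an affinoid open $V_i\subset U$. Choose $\delta\in|F^\times|$ with $\|f\|\ge\delta$. Shrink $\Gamma$ so that $|\gamma f_j-f_j|\le|\varpi|\delta$ for all $\gamma$ and $j$.

For a suitable $m$, Lemma 2.1 gives $h_{ij}\in\mathcal O(V_i)$ with $|h_{ij}-f_j^m|\le|\varpi|\,\|f\|^m$. Replacing every $f_j$ by $f_j^m$ does not change the $X_i$. So we may assume that
$$|h_{ij}-f_j|\le|\varpi|\,\|f\|\quad\text{on the preimage of }V_i. \tag{1}$$
It follows that $\max_j|h_{ij}|=\|f\|$ there. It also follows that $X_i$ is the preimage of the rational subset
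$$U_i=\{x\in V_i:\ |h_{ij}(x)|\le|h_{ii}(x)|\text{ for all }j\}.$$
The $U_i$ form an affinoid cover of $U$. This description survives further shrinking of $\Gamma$.

**Step 2. Approximate generators.** Write $\overline{\mathcal O}(Y)=\mathcal O^+(Y)/\mathcal O^{\circ\circ}(Y)$. Since $X_i\to U_i$ is surjective, $\overline{\mathcal O}(U_i)$ is a subring of $\overline{\mathcal O}(X_i)$. By the definition of a rational localization, $\overline{\mathcal O}(X_i)$ is integral over the image of $A^+[f_1/f_i,\dots,f_N/f_i]$.

Since $U_i$ is reduced and $F$ is discretely valued, $\mathcal O^+(U_i)$ is topologically of finite type over $\mathcal O_F$ [BGR, §6.4.1]. Hence there are $t_1,\dots,t_s\in A^+$ such that, for every $i$, each element of $\overline{\mathcal O}(U_i)$ is integral over the $\kappa$-algebra generated by the $t_a$ and the $f_j/f_i$.

This property survives shrinking $\Gamma$, because a finite map of affinoids induces an integral map on $\mathcal O^+$. It also survives replacing the $t_a$ by powers. By Lemma 2.1 we may therefore assume that there are $\tau_{ia}\in\mathcal O^+(U_i)$ with
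$$|\tau_{ia}-t_a|\le|\varpi|\quad\text{on }X_i. \tag{2}$$
The kernel of $\mathcal O^+(U_i)/\varpi\to\overline{\mathcal O}(U_i)$ consists of nilpotent elements. So (1) and (2) imply that
$$\mathcal O^+(U_i)/\varpi\ \text{ is finite over }\ \kappa[\,\tau_{ia},\ h_{ij}/h_{ii}\,]_{a,j}. \tag{3}$$

**Step 3. A formal model with an ample line bundle.** Put $\mathfrak U_i=\mathrm{Spf}\,\mathcal O^+(U_i)$. The intersection $U_i\cap U_j$ is the locus $|h_{ij}/h_{ii}|=1$ in $U_i$. So $\mathcal O^+(U_i\cap U_j)$ is the completed localization of $\mathcal O^+(U_i)$ at $h_{ij}/h_{ii}$. The $\mathfrak U_i$ therefore glue to a formal model $\mathfrak U$ of $U$. Let $\mathfrak U_0$ be its reduction modulo $\varpi$.

The function $h_{ii}$ is a unit on $U_i$, and $|h_{ii}|=\|f\|=|h_{jj}|$ on $U_i\cap U_j$. The modules $h_{ii}\mathcal O_{\mathfrak U_i}$ thus glue to a line bundle
$$\mathcal L\subset\mathcal O_{\mathfrak U}[1/\varpi].$$
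By (1), for fixed $j$ the $h_{ij}$ glue to a section $\bar f_j$ of $\mathcal L/\varpi$. Its nonvanishing locus is $\mathfrak U_j$. By (2), for fixed $a$ the $\tau_{ia}$ glue to a function $\bar t_a$ on $\mathfrak U_0$. We obtain a morphism
$$(\bar f,\bar t):\mathfrak U_0\longrightarrow\mathbb P^{N-1}_\kappa\times\mathbb A^s_\kappa ,$$
which is finite by (3). So $\mathfrak U_0$ is projective over $\mathbb A^s_\kappa$, and $\mathcal L/\varpi$ is ample.

**Step 4. Lifting.** By Serre vanishing, fix $n\ge1$ with $H^1(\mathfrak U_0,\mathcal L^n/\varpi)=0$. The Čech complex of $\mathcal L^n$ for the cover $(\mathfrak U_i)$ has $\varpi$-adically complete, torsion-free terms. Successive approximation gives $\check H^1(\mathfrak U,\mathcal L^n)=0$. In particular each $\bar f_j^{\,n}$ lifts to a section
$$\tilde f_j\in H^0(\mathfrak U,\mathcal L^n)\subset\mathcal O(U).$$

Choose $e$ with $\varpi^e\mathcal O_{\mathfrak U}\subset\mathcal L^n\subset\varpi^{-e}\mathcal O_{\mathfrak U}$, and put $c=2e$. Multiplication by $\varpi^c$ on $\mathcal O_{\mathfrak U}$ factors through $\mathcal L^n$. So $\varpi^c$ kills $\check H^1(\mathfrak U,\mathcal O_{\mathfrak U})$.

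On overlaps we have $\tau_{ia}\equiv\tau_{ja}\pmod\varpi$. Since $p\in(\varpi)$, their $p^c$-th powers agree modulo $\varpi^{c+1}$. Applying the previous paragraph to the cocycle $(\tau_{ia}^{p^c}-\tau_{ja}^{p^c})/\varpi^{c+1}$, we find $u_{ia}\in\mathcal O^+(U_i)$ with
$$\tau_{ia}^{p^c}-\tau_{ja}^{p^c}=\varpi(u_{ia}-u_{ja}).$$
The functions $\tau_{ia}^{p^c}-\varpi u_{ia}$ glue to a function $\tilde t_a\in\mathcal O^+(U)$ lifting $\bar t_a^{\,p^c}$.

**Step 5. Conclusion.** The pair $(\tilde f,\tilde t)$ maps $\mathfrak U$ to the formal completion of $\mathbb P^{N-1}\times\mathbb A^s$ over $\mathcal O_F$. Modulo $\varpi$, this map is $(\bar f,\bar t)$ followed by a finite power map. Hence it is finite, and so is its generic fibre $U\to\mathbb P^{N-1}\times\mathbb B^s$. Here $\mathbb B^s$ is the closed unit polydisc.

On $U$ the $\tilde f_j$ are functions with no common zero. The finite map above therefore factors through a map
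$$U\to(\mathbb A^N\smallsetminus0)\times\mathbb B^s.$$
This map is finite, because $\mathbb A^N\smallsetminus0\to\mathbb P^{N-1}$ is separated. Finally, $\|\tilde f\|$ is bounded above and bounded away from zero. So $U\to\mathbb A^N\times\mathbb B^s$ is finite and has image in a closed polydisc. A space finite over an affinoid is affinoid. ∎

*Proof of Theorem E(b).* Assume that $U$ is connected, and pull the $g_j$ back to $\widehat U$. By (a) and (F2) there are a finite Galois cover $U''\to U$ and $g_j'\in\mathcal O(U'')$ with $|g_j-g_j'|\le1$. The preimage of $U'$ in $U''$ is then $\{\|g'\|\le1\}$, and it is Galois stable. So $U'$ is the locus where all coefficients of the polynomials $\prod_\sigma(Y-\sigma g_j')\in\mathcal O(U)[Y]$ have absolute value at most $1$. ∎

The last two sentences also show that the property of being a Weierstrass domain descends along finite Galois covers.

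## 3. Perfectoid covers of shtuka spaces

### 3.1. Shtukas

Let $T=\mathrm{Spa}(R,R^+)$ be affinoid perfectoid over $C^\flat$. Let $\mathcal X_T$ be the relative Fargues–Fontaine curve. The untilt $R^\sharp$ over $C$ defines a divisor $\infty$, with completed ring $B_{\rm dR}^+(R^\sharp)$ and parameter $\xi$. Let $\mathcal E_b$ be the $G$-bundle attached to $b$. Fix a trivialization of it over $B^+_{\rm dR}(C)$.

A trivialization $\alpha$ of $\mathcal E_b$ outside $\infty$, meromorphic along $\infty$, determines an element $g_\alpha\in G(B_{\rm dR}(R^\sharp))$. Let $\mathrm{Sht}(T)$ be the set of those $\alpha$ for which $g_\alpha$ defines a point of $\mathrm{Gr}_{\le\mu}$. The sign convention for $\mu$ does not matter, since $\mu$ is arbitrary.

We recall from [SW20, Lectures 23 and 24] that $\mathrm{Sht}\to\mathrm{Gr}_{\le\mu}$ is a $G(\mathbb Q_p)$-torsor over an open subset. The quotient $\mathrm{Sht}_K=\mathrm{Sht}/K$ is separated and étale over $\mathrm{Gr}_{\le\mu}$. For a local Shimura datum, $M_K$ is smooth, separated and partially proper over $\breve E$.

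**Lemma 3.1.** *The following loci are Zariski closed in $T$.*

1. *The locus where a given $x\in B_{\rm dR}(R^\sharp)$ lies in $\xi^nB^+_{\rm dR}$.*
2. *The locus where a given section $s\in H^0(\mathcal X_T,\mathcal F)$ vanishes, for a vector bundle $\mathcal F$ on $\mathcal X_{C^\flat}$.*
3. *The locus where a given $g\in G(B_{\rm dR}(R^\sharp))$ defines a point of $\mathrm{Gr}_{\le\lambda}$.*

*Proof.* (1) Suppose that $x\in\xi^mB_{\rm dR}^+(R^\sharp)$. The condition $x\in\xi^{m+1}B^+_{\rm dR}$ is the vanishing of one element of $R^\sharp$. Pass to its vanishing locus and repeat, using (F3).

(2) Choose $n$ such that all slopes of $\mathcal F(-n\infty)$ are negative. This bundle has no nonzero sections over any base [FS, Proposition II.2.5]. So $s$ vanishes exactly when it vanishes modulo $\xi^n$, and (1) applies.

(3) For a dominant weight $\chi$, let $V_\chi$ be the irreducible representation of $G$ over $\overline{\mathbb Q}_p\subset B_{\rm dR}^+(C)$. Suppose that $g$ has Cartan type $\nu$ at a geometric point. Then the least $\xi$-valuation of a matrix entry of $g$ on $V_\chi$ is $\langle w_0\chi,\nu\rangle$.

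Now $\nu\le\lambda$ holds exactly when $\nu$ and $\lambda$ have the same class in $\pi_1(G)$ and $\langle w_0\chi,\nu\rangle\ge\langle w_0\chi,\lambda\rangle$ for all $\chi$. The first condition is open and closed, so it is cut out by an idempotent. The second is Zariski closed by (1). ∎

For a vector bundle $\mathcal F$, write $\mathrm{BC}(\mathcal F)$ for the sheaf $T\mapsto H^0(\mathcal X_T,\mathcal F)$. Choose a closed embedding $G\subset\mathrm{SL}(V)$ over $\mathbb Q_p$. Choose $N$ so large that every $\alpha\in\mathrm{Sht}(T)$ has a pole of order at most $N$ on $V$, and that all slopes of
$$\mathcal E=\mathcal E_b(V)(N\infty)$$
are at least $1$. Evaluating $\alpha$ on $V$ gives a $G(\mathbb Q_p)$-equivariant monomorphism
$$\mathrm{Sht}\longrightarrow\mathcal H:=\mathrm{Hom}_{\mathbb Q_p}(V,\mathrm{BC}(\mathcal E)).$$

**Lemma 3.2.** *For every affinoid perfectoid $T\to\mathcal H$, the fibre product $\mathrm{Sht}\times_{\mathcal H}T$ is Zariski closed in $T$.*

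*Proof.* The group $G$ is closed in $\mathrm{End}(V)$. So on the schematic curve, the torsor $\mathcal E_b$ is a closed subscheme of the vector bundle $\mathrm{Hom}(V,\mathcal E_b(V))$. The complement of $\infty$ is affine. Over it, this subscheme is cut out by polynomials whose coefficients have poles only at $\infty$.

Evaluating such a polynomial at the given point of $\mathcal H(T)$ gives a section of some $\mathcal O(n\infty)$ on $\mathcal X_T$. The point comes from a meromorphic trivialization $\alpha$ exactly where all these sections vanish. This locus is Zariski closed by Lemma 3.1(2). Inside it, the bound by $\mu$ is Zariski closed by Lemma 3.1(3). ∎

### 3.2. The exhaustion

The space $\mathcal H$ need not be perfectoid, but it is a quotient of a perfectoid polydisc. Applying [FS, Proposition II.3.1] to $\mathcal E(-1)$ gives an exact sequence
$$0\to\mathcal O^{r}\to\mathcal O(1)^m\to\mathcal E\to0$$
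on $\mathcal X_{C^\flat}$. Since $H^1(\mathcal X_T,\mathcal O)$ vanishes pro-étale locally on $T$, we get an exact sequence of sheaves
$$0\to L\to\mathbb D\to\mathcal H\to0,\qquad L=\mathrm{Hom}(V,\mathbb Q_p^r),\quad\mathbb D=\mathrm{Hom}(V,\mathrm{BC}(\mathcal O(1))^m).$$
It is equivariant for $G(\mathbb Q_p)$ acting through $V$.

The sheaf $\mathrm{BC}(\mathcal O(1))$ is the multiplicative group $1+R^{\circ\circ}$ [FS, Proposition II.2.2]. Choose a basis of a $K$-stable lattice in $V$. Then $\mathbb D$ is a perfectoid open polydisc with coordinates $x_i\in1+R^{\circ\circ}$. We write its group law additively and put $\|x\|=\max_i|x_i-1|$. This norm is ultrametric, and $\|x-z\|=\max_i|x_i-z_i|$.

For $\rho\in|C^{\flat\times}|$ with $\rho<1$, the closed polydisc $\mathbb D_\rho=\{\|x\|\le\rho\}$ is an open, $K$-stable $\mathbb Z_p$-submodule. Since $\|px\|=\|x\|^p$, the $\mathbb Z_p$-module $L_\rho=L\cap\mathbb D_\rho$ is open in $L$ and contains no line. It is therefore a lattice. Put
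$$X_\rho=\mathrm{Sht}\times_{\mathcal H}\mathbb D_\rho,\qquad\Gamma_\rho=L_\rho\rtimes K,\qquad S_\rho=X_\rho/\Gamma_\rho .$$

**Proposition 3.3.**

1. *$X_\rho$ is Zariski closed in $\mathbb D_\rho$. In particular it is affinoid perfectoid.*
2. *$X_\rho\to S_\rho$ is a $\Gamma_\rho$-torsor. The $S_\rho$ form an increasing family of quasi-compact opens covering $\mathrm{Sht}_K$.*
3. *For $\rho<\rho'$, the preimage of $S_\rho$ in $X_{\rho'}$ is defined by finitely many inequalities $|g_j|\le1$.*

*Proof.* Part (1) is Lemma 3.2. For (2), the map $\mathrm{Sht}\times_{\mathcal H}\mathbb D\to\mathrm{Sht}_K$ is a torsor under $L\rtimes K$, and the quotients $\mathbb D_\rho/L_\rho$ are $K$-stable opens exhausting $\mathcal H=\mathbb D/L$.

The preimage in (3) is $X_{\rho'}\cap(L_{\rho'}+\mathbb D_\rho)$. Let $\Sigma\ni 0$ be a set of representatives for the finite group $L_{\rho'}/L_\rho$. For $\delta\ge\rho$ put
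$$\Theta(\delta)=\prod_{z\in\Sigma}\max(\delta,\|z\|).$$
This is independent of the representatives and strictly increasing in $\delta$.

Given a point $x$, choose $z_0\in\Sigma$ nearest to $x$, and put $\delta=\max(\rho,\|x-z_0\|)$. The ultrametric inequality gives $\max(\rho,\|x-z\|)=\max(\delta,\|z-z_0\|)$ for every $z\in\Sigma$. The product of these quantities is $\Theta(\delta)$. Hence
$$L_{\rho'}+\mathbb D_\rho=\Big\{x:\ \prod_{z\in\Sigma}\max(\rho,\|x-z\|)\le\Theta(\rho)\Big\}.$$
The product on the right is the maximum of the absolute values of finitely many polynomials in the $x_i$. Rescaling these gives the $g_j$. The functions $g_j^\sharp$ define the same subset of the untilt. ∎

### 3.3. Proof of Theorem A

By (F1), $S_\rho$ descends to a quasi-compact open $S_{\rho,F}\subset M_{K,F}$ for some finite Galois extension $F/\breve E$. The composite $X_\rho\to S_\rho\to S_{\rho,F}$ is a pro-finite-étale cover. By Theorem E(a), $S_{\rho,F}$ is affinoid.

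Since $M_K$ is separated, the intersection of the $\mathrm{Gal}(F/\breve E)$-conjugates of $S_{\rho,F}$ is affinoid. It descends to an affinoid open $U_\rho\subset M_K$, independent of $F$. Any quasi-compact open of $M_K$ has its base change contained in some $S_\rho$, and is then contained in $U_\rho$. So the $U_\rho$ exhaust $M_K$.

Let $\rho<\rho'$, and take $F$ large enough for both. By Proposition 3.3(3) and Theorem E(b), $S_{\rho,F}$ is a Weierstrass domain in $S_{\rho',F}$. Intersecting the conjugates shows that $U_{\rho,F}$ is a Weierstrass domain in $U_{\rho',F}$. Hence $U_\rho$ is a Weierstrass domain in $U_{\rho'}$, and $\mathcal O(U_{\rho'})\to\mathcal O(U_\rho)$ has dense image.

Finally, $M_K$ is partially proper. So each $U_\rho$ is relatively compact in some quasi-compact open, and hence in some $U_{\rho'}$. A suitable sequence $\rho_n\to1$ gives a Stein exhaustion. ∎

## 4. Vanishing below the middle degree

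In this section all spaces are diamonds over $C^\flat$, and functions are taken in characteristic $p$. Put $\varpi=p^\flat$. Then $C^\flat$ is the completed separable closure of $\overline{\mathbb F}_p((\varpi))$.

### 4.1. Charts

A *$p$-cover* is a finite composite of torsors under pro-$p$ groups. If $q$ is a $p$-cover and $\mathcal F$ is an $\mathbb F_\ell$-sheaf, then averaging shows that $\mathcal F$ is a direct summand of $Rq_*q^*\mathcal F$.

Let $Y$ be a separated, cohomologically smooth, locally spatial diamond. A *$d$-chart* is a quasi-compact open of $Y$ that has a $p$-cover by a space separated and étale over $\mathbb B^d_{C^\flat}$. We say that $Y$ *has $d$-charts* if such opens cover it. This property passes to spaces that are separated and étale over $Y$.

**Lemma 4.1.** *The Schubert cell $\mathrm{Gr}_\lambda$ has $d_\lambda$-charts, where $d_\lambda=\dim\mathrm{Gr}_\lambda$.*

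*Proof.* By [FS, Proposition VI.2.4], $\mathrm{Gr}_\lambda$ is cohomologically smooth and is an iterated torsor over a flag variety under homogeneous vector bundles. These bundles are trivial on the translates of the big cell. So $\mathrm{Gr}_\lambda$ is covered by opens that are towers of $d_\lambda$ torsors under $\mathbb G_a=(\mathbb A^1_C)^\diamond$ over a point.

We show by induction on $d$ that, in a tower $Y$ of length $d$, every quasi-compact open lies in an open having a $p$-cover by $\mathbb B^d$. We have $\mathbb G_a=\mathrm{BC}(\mathcal O(1))/\mathbb Q_p$. As in §3.2, $\mathbb G_a$ is therefore an increasing union of open subgroups $N_\rho$, each having a $\mathbb Z_p$-torsor isomorphic to $\mathbb B^1$.

Let $Y\to Y_1$ be the last torsor. By induction, the image of the given quasi-compact open lies in an open $Y_1'$ with a $p$-cover $T=\mathbb B^{d-1}\to Y_1'$. As a diamond, $T$ is affinoid perfectoid. So $H^1_v(T,\mathbb G_a)=0$ [Sch, Proposition 8.8], and $Y\times_{Y_1}T\cong T\times\mathbb G_a$.

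The descent cocycle is defined on the quasi-compact space $T\times_{Y_1'}T$. It thus takes values in $N_\rho$ for $\rho$ close to $1$. For such $\rho$, the open $T\times N_\rho$ descends to an open $Y'\subset Y$ with the $p$-cover $T\times\mathbb B^1$. For $\rho$ close enough to $1$, $Y'$ contains the given open. ∎

### 4.2. Specialization

Let $\mathbf C$ be a complete algebraically closed extension of $C^\flat$, with residue field $k$. Let $\nu:\mathbb B^n_{\mathbf C,\text{ét}}\to\mathbb A^n_{k,\text{ét}}$ be the specialization morphism.

For torsion sheaves, $R\nu_*$ commutes with restriction to a closed subscheme and its pseudo-adic preimage [Hub2, Theorem 3.5.8 and Corollary 3.5.11]. Equivalently, if $j$ is an open immersion into $\mathbb A^n_k$ and $J$ is the inclusion of its preimage in $\mathbb B^n$, then
$$R\nu_*J_!=j_!R\nu_*. \tag{4}$$

The next lemma is the usual semiperversity of nearby cycles; compare [BBD, 4.4.2].

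**Lemma 4.2.** *Let $T$ be a cofiltered limit of affinoid rigid spaces over $\mathbf C$ of dimension at most $d$, and let $g:T\to\mathbb B^n$ be a map. Let $y\in\mathbb A^n_k$ be a point whose closure has dimension $a$. Then the geometric stalk of $R^q(\nu g)_*\mathbb F_\ell$ at $y$ vanishes for $q>d-a$.*

*Proof.* By the lifting property of étale maps, $\nu g$ depends only on $g$ modulo topologically nilpotent functions. So we may assume that $g$ comes from a finite stage, after a Frobenius twist. By (F1) we may then assume that $T$ is an affinoid rigid space.

Choose $a$ coordinates that are algebraically independent at $y$. They define projections to $\mathbb A^a_k$ and to $\mathbb B^a$. The stalk is the colimit of the groups $H^q(T_V,\mathbb F_\ell)$, where $V$ runs over the affine étale neighbourhoods of the geometric point and $T_V$ is the corresponding affinoid étale over $T$.

We may first pass to the limit over the étale neighbourhoods of the generic point of $\mathbb A^a_k$. This replaces $T_V$ by $T_V\times_{\mathbb B^a}\mathrm{Spa}\,F'$, where $F'$ is the completed maximal unramified extension of the residue field of the Gauss point. This fibre is an $F'$-affinoid of dimension at most $d-a$.

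The field $F'$ has divisible value group and separably closed residue field, so its absolute Galois group is pro-$p$. The cohomology of the fibre therefore injects into its geometric cohomology. The latter vanishes above degree $d-a$, by Artin vanishing for affinoids [BM, Theorem 7.3] and Huber's comparison theorem [Hub2, §3.2]. ∎

### 4.3. Artin vanishing for quotients of affinoid perfectoid spaces

**Theorem 4.3.** *Let $X$ be Zariski closed in a perfectoid closed polydisc over $C^\flat$. Let $X\to S$ be a torsor under a pro-$p$ group $\Gamma$, with $S$ a spatial diamond. Let $Z\subset S$ be a closed subset whose preimage in $X$ is Zariski closed. Suppose that $S^\circ=S\smallsetminus Z$ has $d$-charts, and let $j:S^\circ\to S$ be the inclusion. Then*
$$H^q(S,j_!\mathbb F_\ell)=0\qquad\text{for }q>d.$$

*Proof.* For an open subset $O$, write $\mathbb F_{\ell,O}$ for the extension by zero of the constant sheaf on $O$. Let $X^\circ$ be the preimage of $S^\circ$. By averaging, it suffices to prove that $H^q(X,\mathbb F_{\ell,X^\circ})=0$ for $q>d$.

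Cohomology commutes with filtered colimits. So it suffices to enlarge any given quasi-compact open $O_0\subset X^\circ$ to a quasi-compact open $O\subset X^\circ$ with $H^q(X,\mathbb F_{\ell,O})=0$ for $q>d$.

**Step 1. The Morse function.** Choose finitely many functions $g_a$ vanishing on $X\smallsetminus X^\circ$, with $\|g\|\ge1$ on $O_0$. The open set $\{\|g\|\le|\varpi|^2\}$ and the preimages of the charts cover $X$. By (F4), refine this cover to one of the form $\{|h_\beta|=\|h\|\}_\beta$. Rescale so that $1\le\|h\|\le|\varpi|^{-M}$ for some integer $M\ge1$.

Let $f=(f_1,\dots,f_N)$ be the family of all products $g_a^Mh_\beta$. Then $\|f\|=\|g\|^M\|h\|$. Put
$$O=\{\|f\|\ge1\},\qquad X_i=\{|f_i|=\|f\|\ge1\}.$$
We have $O_0\subset O\subset X^\circ$, and $\|g\|\ge|\varpi|$ on $O$. If $f_i=g_a^Mh_\beta$, then $X_i\subset\{|h_\beta|=\|h\|\}$. It follows that each nonempty $X_i$ maps into a chart.

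By (F1), it suffices to prove the vanishing on $X/\Gamma'$ for all small open subgroups $\Gamma'$. So we may assume that $|\gamma f_i-f_i|\le|\varpi|$ for all $\gamma\in\Gamma$. Then the $X_i$ descend to $S$, and so do the conditions $\|f\|\le c$ and $\|f\|\ge c$ for $c>|\varpi|$. Let $\mathcal F=\mathbb F_{\ell,O/\Gamma}$. We must show that $H^q(S,\mathcal F)=0$ for $q>d$.

**Step 2. The local structure.** The space $X_i/\Gamma$ has a $p$-cover $T_i$ that is quasi-compact, separated and étale over $\mathbb B^d$. The space
$$X_i'=X_i\times_{X_i/\Gamma}T_i$$
is a $p$-cover of the rational subset $X_i$, so it is affinoid perfectoid. It is also a $\Gamma$-torsor over $T_i$.

By (F1), $T_i$ descends to a smooth rigid space over a finite extension of $\overline{\mathbb F}_p((\varpi))$. Theorem E shows that $T_i$ is affinoid. Thus $X_i'$ is a cofiltered limit of affinoids of dimension $d$. The same holds for its rational subsets, also after extension of scalars.

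Now extend scalars to a complete algebraically closed field $\mathbf C$ with value group $\mathbb R_{>0}$. This does not change cohomology [Sch, Theorem 19.5]. For real $c\ge1$ define the quasi-compact opens
$$S_c=\{\|f\|\le c\},\qquad E_c=\{\|f\|=c\}$$
of $S$. For $c>1$ also define the open set $S_{<c}=\bigcup_{1\le c'<c}S_{c'}$.

**Step 3. The Morse groups.** We claim that
$$H^q(S_c,\mathbb F_{\ell,E_c})=0\qquad\text{for }q>d. \tag{5}$$
Let $X(c)$ be the preimage of $S_c$ in $X$. By averaging we may prove the claim on $X(c)$.

Let $t_1,\dots,t_s$ be coordinates on the ambient polydisc, scaled to radius $1$. Choose $w\in\mathbf C$ with $|w|=c$. The map
$$\iota=(f/w,\,t):X(c)\longrightarrow\mathbb B^N\times\mathbb B^s$$
is a closed immersion. Let $\Omega=(\mathbb A^N_k\smallsetminus0)\times\mathbb A^s_k$, with inclusion $j_\Omega$. Its preimage in $X(c)$ is the preimage of $E_c$. By (4), the cohomology in question is
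$$H^q(\mathbb A^{N+s}_k,\ j_{\Omega!}\Psi),\qquad\Psi=(R(\nu\iota)_*\mathbb F_\ell)|_\Omega .$$

Consider the open subset of $\Omega$ where the $i$-th coordinate is nonzero, for $i\le N$. Its preimage is the rational subset $\{|f_i|=c\}$ of $X_i$. On this open subset, $\Psi$ is a direct summand of the pushforward from the corresponding rational subset of $X_i'$. By Step 2 and Lemma 4.2, the sheaf $\mathcal H^m(\Psi)$ vanishes at all points of dimension greater than $d-m$.

Artin's theorem for affine schemes [SGA4, XIV, §3] now gives $H^n(\mathbb A_k^{N+s},j_{\Omega!}\mathcal H^m(\Psi))=0$ for $n>d-m$. This proves (5).

**Step 4. Continuity in $c$.** We use [Sch, Theorem 25.1]. It states that, on a quasi-compact, separated, cohomologically smooth diamond over $\mathbf C$, a constructible $\mathbb F_\ell$-sheaf has finite cohomology and is reflexive for $D=R\mathcal Hom(-,\mathbb F_\ell)$.

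We also use the following observation. If $e$ is a quasi-compact open immersion, then $Re_*\mathbb F_\ell$ is the constant sheaf on the closure of its image. Indeed, a quasi-compact open in a strict localization is either empty or strictly local.

We prove three statements.

*(i) The groups $H^q(S_c,\mathcal F)$ are finite.*

Choose $c_0$ with $|\varpi|<c_0<1$. The sheaf $\mathcal F$ vanishes on $\{\|f\|\le c_0\}$. By Mayer–Vietoris we may replace $S_c$ by $\{c_0\le\|f\|\le c\}$. This is a quasi-compact open of $S^\circ$, so the cited theorem applies.

*(ii) $\varinjlim_{c'>c}H^q(S_{c'},\mathcal F)=H^q(S_c,\mathcal F)$.*

By (F1), the left side is the cohomology of $\bigcap_{c'>c}S_{c'}$, which is the closure of $S_c$. Let $e$ be the inclusion of $S_c$ in this closure. The additional points lie in $O/\Gamma$, where $\mathcal F$ is constant. By the observation, $\mathcal F\to Re_*e^*\mathcal F$ is an isomorphism.

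*(iii) For $c>1$ and $q>d$, the map $H^q(S_c,\mathcal F)\to\varprojlim_{c'<c}H^q(S_{c'},\mathcal F)$ is injective.*

Let $u:S_{<c}\to S_c$ be the inclusion. We claim that there is a distinguished triangle
$$\mathbb F_{\ell,E_c}\to\mathcal F\to Ru_*u^*\mathcal F\to \tag{6}$$
on $S_c$. This is clear on $S_{<c}$. So it suffices to check it on the cohomologically smooth open $Y=\{1\le\|f\|\le c\}$, where $\mathcal F$ is constant.

Let $e:E_c\to Y$ be the inclusion. The complement of $Y\cap S_{<c}$ in $Y$ is the closure of $E_c$. The observation therefore gives a triangle $u_!\mathbb F_\ell\to\mathbb F_\ell\to Re_*\mathbb F_\ell\to$ on $Y$. Apply $D$. We have $D(u_!\mathbb F_\ell)=Ru_*\mathbb F_\ell$ and $D(Re_*\mathbb F_\ell)=DD(e_!\mathbb F_\ell)=e_!\mathbb F_\ell$. This proves (6).

By (5) and (6), $H^q(S_c,\mathcal F)$ injects into $H^q(S_{<c},\mathcal F)$. By (i) there is no $\varprojlim^1$ term, so the latter group is the inverse limit. This proves (iii).

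**Step 5. Conclusion.** Suppose that $\alpha\in H^q(S,\mathcal F)$ is nonzero, with $q>d$. Let $I$ be the set of $c\ge1$ with $\alpha|_{S_c}=0$.

On $S_1$ we have $\mathcal F=\mathbb F_{\ell,E_1}$, so $1\in I$ by (5). The set $I$ is an interval. It is bounded because $S_c=S$ for large $c$. By (iii) it contains its supremum, and by (ii) it has no largest element. This is a contradiction. ∎

### 4.4. Proof of Theorem B

By the Hochschild–Serre spectral sequence we may replace $K$ by a normal open subgroup. So assume that $K$ is pro-$p$. Then each $\Gamma_\rho$ is pro-$p$.

First let the coefficients be a field of characteristic $\ell$. For $\lambda\le\mu$, let $S_{\rho,\le\lambda}$ and $S_{\rho,\lambda}$ be the preimages in $S_\rho$ of $\mathrm{Gr}_{\le\lambda}$ and $\mathrm{Gr}_\lambda$. By Lemma 3.1(3), the preimages in $X_\rho$ of $\mathrm{Gr}_{\le\lambda}$ and of its boundary are Zariski closed. By Lemma 4.1, $S_{\rho,\lambda}$ has $d_\lambda$-charts. Theorem 4.3, applied to $S_{\rho,\le\lambda}$, gives
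$$H^q(S_\rho,\ j_{\lambda!}\mathbb F_\ell)=0\qquad\text{for }q>d_\lambda,$$
where $j_\lambda$ is the inclusion of $S_{\rho,\lambda}$.

The Verdier dual $\mathcal S^*$ of $\mathcal S$ lies in the Satake category. Its restriction to $\mathrm{Gr}_\lambda$ has constant cohomology sheaves, in degrees at most $-d_\lambda$ [FS, §§VI.6–VI.7]. Filtering by strata gives $R\Gamma(S_\rho,\mathcal S^*)\in D^{\le0}$.

Since $S_\rho$ is étale over $\mathrm{Gr}_{\le\mu}$, this complex is the linear dual of $R\Gamma_c(S_\rho,\mathcal S)$. Hence $R\Gamma_c(S_\rho,\mathcal S)\in D^{\ge0}$. Passing to the colimit over $\rho$ proves the theorem in characteristic $\ell$.

For $\Lambda=\overline{\mathbb Q}_\ell$, choose an integral form $\mathcal S^\circ$ of $\mathcal S$ in the Satake category, over the integers of a finite extension of $\mathbb Q_\ell$. By definition,
$$R\Gamma_c(\mathrm{Sht}_K,\mathcal S)=\varinjlim_\rho\Big(R\varprojlim_nR\Gamma_c(S_\rho,\mathcal S^\circ/\ell^n)\Big)\otimes\overline{\mathbb Q}_\ell .$$
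Each $\mathcal S^\circ/\ell^n$ is an iterated extension of Satake sheaves in characteristic $\ell$. All the operations in the formula preserve $D^{\ge0}$.

For minuscule $\mu$, taking $\mathcal S=\Lambda[d_\mu]$ gives the last assertion. ∎

## 5. Supercuspidal representations

Let $b$ be basic, with stratum $i_b$. Put
$$\Phi=i_b^*T_Wi_{1!}:D(G(\mathbb Q_p),\Lambda)\to D(G_b(\mathbb Q_p),\Lambda).$$
After decomposing $W$ under the centre of $\widehat G$, we may assume that its Satake sheaf is supported on a single Schubert variety. The functor $\Phi$ commutes with colimits. For pro-$p$ groups $K$ we have
$$\Phi(\text{c-Ind}_K^{G(\mathbb Q_p)}\Lambda)=R_K:=R\Gamma_c(\mathrm{Sht}_K,\mathcal S),$$
compatibly with Hecke actions [FS, §IX.3], [HKW, §6.4]. Here $\mathcal S$ is the Satake sheaf of $W$ or of its dual, according to conventions. Thus $\Phi(\pi)=R\otimes^{\mathbb L}_{G(\mathbb Q_p)}\pi$, where $R=\varinjlim R_K$. By Theorem B, $R_K$ and $R$ lie in $D^{\ge0}$.

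Let $G\to Q$ be the maximal split torus quotient. Let $G^1$ be the kernel of $G(\mathbb Q_p)\to Q(\mathbb Q_p)/Q(\mathbb Z_p)$. If $\mathrm{Sht}$ is nonempty, it maps to a shtuka space for $Q$, which is a $Q(\mathbb Q_p)$-torsor over a point. So $\mathrm{Sht}$ is a disjoint union of open and closed pieces that are freely permuted by $G(\mathbb Q_p)/G^1$. In particular,
$$H^i(R)=\text{c-Ind}_{G^1}^{G(\mathbb Q_p)}N^i \tag{7}$$
for a smooth $G^1$-representation $N^i$.

**Lemma 5.1.** *Let $\Lambda=\overline{\mathbb Q}_\ell$, and let $\pi$ be irreducible and supercuspidal. Then $\Phi(\pi)\in D^{\ge0}$. If $\pi^\vee$ is a subquotient of $H^i(R)$, then $H^i\Phi(\pi)\ne0$.*

*Proof.* The restriction $\pi|_{G^1}$ is a finite sum of irreducible representations with compactly supported matrix coefficients. These are projective and injective. By (7), $H^i\Phi(\pi)=(N^i\otimes\pi)_{G^1}$, which vanishes for $i<0$.

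If $\pi^\vee$ is a subquotient of $H^i(R)$, then some constituent of $\pi^\vee|_{G^1}$ is a subquotient of $N^i$. It is then a direct summand, so $(N^i\otimes\pi)_{G^1}\ne0$. ∎

*Proof of Corollary D.* Take $\mathcal S=\overline{\mathbb Q}_\ell[d]$, and let $\pi$ be supercuspidal. Under the hypotheses of the corollary, [Ham, Theorem 1.2] gives the following duality. If an irreducible representation occurs in $H^q\Phi(\pi)$, then its Zelevinsky dual occurs in $H^{r'-q}\Phi(\pi^\vee)$, where $r'\le r$ depends on its cuspidal support.

Lemma 5.1 gives $q\ge0$ and $r'-q\ge0$. The second assertion of Lemma 5.1 now proves the corollary. ∎

*Proof of Theorem C.* Let $\varphi$ be the parameter of $\pi$. We use these results of [FS, §§IX.5 and IX.7].

* Excursion operators act naturally on all sheaves on $\mathrm{Bun}_G$ and commute with Hecke operators.
* The parameter of an irreducible representation on a non-basic stratum factors through a proper Levi subgroup. So does the parameter of an irreducible subquotient of a proper parabolic induction.
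* The parameter of $\pi^\vee$ is the Chevalley dual of $\varphi$, so it is again supercuspidal.

**Step 1. Support.** Excursion operators act on $i_{1*}\pi$ and on $T_Wi_{1!}\pi$ through the character defined by $\varphi$. A nonzero non-basic stalk would therefore have an irreducible subquotient with parameter $\varphi$, which is impossible. So $T_Wi_{1!}\pi$ vanishes on the non-basic strata, and $i_{1!}\pi=i_{1*}\pi$. The same holds for $\pi^\vee$.

**Step 2. $\Phi(\pi)\in D^{\ge0}$.** For $\overline{\mathbb Q}_\ell$ this is Lemma 5.1. Let $\Lambda=\overline{\mathbb F}_\ell$, and let $\mathcal C$ be the set of irreducible representations of $G(\mathbb Q_p)$ with parameter $\varphi$.

The operator $T_W$ is a pullback, followed by the tensor product with a bounded complex and by a direct image. So $\Phi$ lowers degrees by a bounded amount. If the claim fails, there are therefore $a>0$ and $\sigma\in\mathcal C$ with
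$$H^{-a}\Phi(\sigma)\ne0,\qquad\Phi(\sigma')\in D^{\ge-a}\ \text{ for all }\sigma'\in\mathcal C.$$

Let $Z_0$ be the group of values at $p$ of the rational central cocharacters of $G$. It is discrete and cocompact in the centre, and $Z_0\cap G^1=1$. Let $\chi$ be the character of $Z_0$ on $\sigma$.

Call a smooth representation *good* if $Z_0$ acts on it by $\chi$ and all its irreducible subquotients lie in $\mathcal C$. A finitely generated good representation is cuspidal. Indeed, a nonzero proper Jacquet module would have an irreducible quotient. This would give a nonzero map to a proper parabolic induction, which has no subquotient in $\mathcal C$.

A finitely generated cuspidal representation on which $Z_0$ acts by a character has finite length [Vig, §§II.2 and II.5]. So every good representation is a union of subrepresentations of finite length, and $\Phi$ sends it into $D^{\ge-a}$.

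Since $\sigma$ is cuspidal, matrix coefficients embed it in $P=\text{c-Ind}_{KZ_0}^{G(\mathbb Q_p)}\chi$ for a small pro-$p$ group $K$. The group $Z_0$ freely permutes the pieces of $\mathrm{Sht}_K$, so each $H^i(R_K)$ is free over $\Lambda[Z_0]$. Hence
$$\Phi(P)=R_K\otimes^{\mathbb L}_{\Lambda[Z_0]}\chi\in D^{\ge0}.$$

By [FS, Proposition IX.5.1], the parameters of the irreducible subquotients of $P$ are trivial on a fixed open subgroup of wild inertia. They thus lie in a scheme of finite type, on which excursion operators separate semisimple parameters up to conjugacy. By noetherianity there are $z_1,\dots,z_n$ in the excursion algebra, vanishing at $\varphi$, such that every irreducible subquotient of $P$ killed by all of them lies in $\mathcal C$.

Put $P_0=P$, and let $P_j$ be the fibre of $z_j:P_{j-1}\to P_{j-1}$. Then $\Phi(P_n)\in D^{\ge0}$. The complex $P_n$ lies in degrees $[0,n]$, and $H^0(P_n)$ contains $\sigma$. Its cohomology groups are finite extensions of subquotients of $P$, and they are killed by powers of the $z_j$. They are therefore finite extensions of good representations.

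The cone $P'$ of $\sigma\to P_n$ thus lies in degrees $[0,n]$ and satisfies $\Phi(P')\in D^{\ge-a}$. In the exact sequence
$$H^{-a-1}\Phi(P')\to H^{-a}\Phi(\sigma)\to H^{-a}\Phi(P_n)$$
both outer terms vanish. This contradicts the choice of $\sigma$.

**Step 3. $\Phi(\pi)\in D^{\le0}$.** This is the duality argument of [Han]. By [FS, Theorem IX.2.2] and Step 1, the Verdier dual of $T_Wi_{1!}\pi$ is
$$T_{W'}i_{1*}\pi^\vee=T_{W'}i_{1!}\pi^\vee$$
for another representation $W'$ of $\widehat G$. Restrict to the open stratum of $b$, and apply Step 2 to $W'$ and $\pi^\vee$. The smooth dual of $\Phi(\pi)$ lies in $D^{\ge0}$, so $\Phi(\pi)\in D^{\le0}$.

This proves the first assertion of Theorem C. The second follows by applying the first, together with Lemma 5.1, to $\pi^\vee$. ∎
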